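\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\ps}{\pi^{\sharp}}
\newcommand{\dpp}{d_{\pi,\psi}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Sad}{\mathcal S^{\rm ad}}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\epsilon}

\begin{document}

\centerline{\Large The graph classes of a twisted Poisson structure}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend the modular class of a Lie algebroid with a twisted Poisson
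structure to a family of classes indexed by Kontsevich's graph cohomology.
We prove that the classes of degree 2 vanish for all real-analytic, Stein,
affine algebraic and formal structures, whatever their singularities.
In particular, Kontsevich's graph flows are trivial on every such Poisson
manifold. They are not always trivial on supermanifolds.
\end{abstract}

\section{Introduction}

This paper has two purposes. The first is to show that the modular class of
a twisted Poisson structure is the first member of a family of
{\it graph classes}. The second is to determine the members of degree 2 of
that family.

The modular class of a Poisson manifold \cite{We} and that of a Lie
algebroid \cite{ELW} have degree 1. Kosmann-Schwarzbach and Laurent-Gengoux
\cite{KL} considered a Lie algebroid $A$ with a {\it twisted Poisson
structure} $(\pi,\psi)$. They proved that an explicit section,
$Z_{\pi,\psi,\lambda}=X_{\pi,\lambda}+Y_{\pi,\psi}$, is a cocycle of $A^*$
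whose class does not depend on the volume form $\lambda$. That class was
later identified with half the modular class of the morphism
$\ps:A^*\to A$ \cite{KW}, and computed for bivectors of constant rank
\cite{KY}. Its known analogues in higher degree are the secondary classes
of Lie algebroids and of their morphisms \cite{CF} \cite{V}, which are
built from traces.

Another source of Poisson cocycles was found by Kontsevich \cite{K1} in
1996. Each suitable cocycle $\gamma$ of his {\it graph complex} defines a
flow $\dot\pi=\gamma(\pi)$ on the Poisson structures of an affine space.
Willwacher \cite{Wi} identified the relevant graph cohomology with the
Grothendieck-Teichm\"uller Lie algebra, and the construction was globalized,
in the untwisted case, in \cite{J} and \cite{DRW}. To our knowledge it has
remained an open question whether $\gamma(\pi)$ is always a Poisson
coboundary in finite dimension; see \cite[\S 7]{Ki}. For the tetrahedron,
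computations show that it is one in dimension 2 \cite{K1} \cite{Bo}, and
for Nambu brackets in dimensions 3 and 4 \cite{BK} \cite{JSK}.

After some preliminaries, we attach in Section \ref{master} a master
equation to $(A,\pi,\psi)$. In Section \ref{classes} we evaluate graph
cocycles on its solutions and obtain well-defined classes in the cohomology
of $A^*$ (Theorem \ref{main1}). The graph with one vertex and one edge
yields $-Z_{\pi,\psi,\lambda}$, so that Theorem 6.1 of \cite{KL} is a
special case. The other graph cocycles have a distinguished primitive
wherever $\pi$ has a certain normal form (Section \ref{tame}). In Section
\ref{obstruction} we show that the obstruction to removing the poles of
this primitive is located in codimension 2, and in Section \ref{vanishing}
we prove, by blowing up, that it vanishes. The outcome is our main result
(Theorem \ref{main2}): {\it over a regular ring containing $\mathbb Q$, all
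the graph classes of degree 2 of any twisted Poisson structure on any Lie
algebroid are zero}. The question above is thereby settled, for all
cocycles and in all dimensions, for polynomial, analytic and formal
structures. For general $C^\infty$ structures we obtain triviality only to
infinite order at each point. In Section \ref{examples} we deduce that the
quantization of an analytic Poisson structure on $\mathbb R^N$ does not
depend on the stable formality morphism used, and we show that the
vanishing theorem fails over arbitrary rings.

Several tools are borrowed. The recursion that solves the master equation
is Fedosov's \cite{Fe}, the equation is modelled on the tight families of
\v Severa \cite{Se}, and the evaluation of graphs follows Kontsevich's
formal geometry \cite{K2}. The use of blow-ups is suggested by Polishchuk's
criterion for lifting Poisson structures \cite{P} and by Seidenberg's
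reduction of plane vector fields \cite{Sei}.

\section{Preliminaries: formal multivectors and graphs}

\subsection{Conventions}

Let $R$ be a commutative $\mathbb Q$-algebra. A {\it Lie algebroid over}
$R$ is a Lie-Rinehart algebra $A$ that is finitely generated and projective
as an $R$-module, e.g., the space of sections of a smooth Lie algebroid.
Its anchor is denoted by $\rho$ and its differential by $d$. It extends to
the localizations of $R$ and, if $R$ is Noetherian and local, to its
completion. We write $(e_i)$ and $(\e^i)$, $1\leqslant i\leqslant N$, for
dual local frames, and we sum over repeated indices.

Forms and multivectors are paired by the determinant. For a bivector
$\pi=\frac12\pi^{ij}e_i\wedge e_j$, we set $\ps\e^i=\pi^{ij}e_j$,
$\iota_\pi(\alpha\wedge\beta)=\pi(\alpha,\beta)$ and
$\{f,g\}=\pi(df,dg)$. A twisted Poisson structure is a bivector $\pi$ with
a closed 3-form $\psi$ such that $\frac12[\pi,\pi]=(\wedge^3\ps)\psi$.
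By \cite{SW} and \cite{R}, $A^*$ is then a Lie algebroid with anchor
$\rho\circ\ps$ and bracket
\begin{equation}\label{bracket}
[\alpha,\beta]_{\pi,\psi}={\mathcal L}_{\ps\alpha}\beta
-i_{\ps\beta}d\alpha+\psi(\ps\alpha,\ps\beta,\cdot),
\end{equation}
and $\ps$ is a morphism. The differential $\dpp$ of $A^*$ therefore
satisfies $\dpp f=-\ps df$ and, for $X\in A$ and $\alpha\in A^*$,
\begin{equation}\label{diff}
\dpp X=[\pi,X]-(\wedge^2\ps)(i_X\psi),\qquad
\dpp\ps\alpha=-(\wedge^2\ps)d\alpha .
\end{equation}

\subsection{Formal multivectors}

Let $\W(A)=\prod_{m\geqslant0}\wedge^\bullet A^*\otimes S^mA^*\otimes
\wedge^\bullet A$. The local generators of the three factors are denoted
by $\e^i$, $y^i$ and $\theta_i$, and have degrees $1$, $0$ and $1$. We also
use the $y$-degree and the $\theta$-degree. The algebra $\W=\W(A)$ carries
the Schouten bracket in the variables $(y,\theta)$, which is linear over
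the forms. For $S$ even, and with left derivatives,
$$[S,\cdot]=-(\partial_{\theta_i}S)\,\partial_{y^i}
-(\partial_{y^i}S)\,\partial_{\theta_i}.$$
Set
$$S_0=\tfrac12\pi^{ij}\theta_i\theta_j-\e^i\theta_i,\qquad
\eta^i=\e^i+\pi^{ij}\theta_j,\qquad
\delta=-[S_0,\cdot]=\eta^i\partial_{y^i}.$$
Let $\ev:\W\to\wedge^\bullet A$ be the morphism of $R$-algebras that sends
$y^i$ and $\eta^i$ to $0$, and $\theta_i$ to $e_i$. It is equal to $-\ps$
on 1-forms, and $\ev\circ\,\delta=0$.

If $\kappa=y^i\partial_{\e^i}$, then $\nu=\delta\kappa+\kappa\delta$ is the
Euler operator of the variables $(y,\eta)$. Hence
\begin{equation}\label{koszul}
\delta E=0\ \text{ and }\ \ev E=0\quad\text{imply}\quad
E=\delta(\kappa\nu^{-1}E).
\end{equation}
None of these operators depends on the frame.

\subsection{Operators defined by graphs}

The graph complex is spanned by the connected graphs without self-loops
whose vertices have valence at least 3. The edges are ordered, and
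reordering them multiplies the graph by the sign of the permutation, so
that graphs with multiple edges vanish. The differential $\mathsf d$ splits
vertices. We give a graph with $n$ vertices and $e$ edges the
{\it degree} $2n-e$, which exceeds the degree used in \cite{Wi} by 2. It is
proved there that the cohomology vanishes in degrees less than 2, and is
the Grothendieck-Teichm\"uller Lie algebra in degree 2.

For $S\in\W$ of degree 2, one defines $\gamma(S)$ as follows. Place a copy
of $S$ at each vertex of $\gamma$, apply
$\partial^{(a)}_{y^i}\partial^{(b)}_{\theta_i}
+\partial^{(a)}_{\theta_i}\partial^{(b)}_{y^i}$ for each edge $ab$, and
multiply. Then $\gamma(S)$ has the degree of $\gamma$. Let $\gamma'(S)$ be
the derivative of the polynomial map $S\mapsto\gamma(S)$. With a suitable
normalization of $\mathsf d$ (see \cite{K1} \cite{Wi}),
\begin{equation}\label{graph}
(\mathsf d\gamma)(S)=[S,\gamma(S)]-(-1)^e\gamma'(S)\big(\tfrac12[S,S]\big).
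\end{equation}
Because of the condition on valences, {\it a term of polynomial degree at
most $2$ in $(y,\theta)$, placed at any vertex, contributes zero}.

We also consider the {\it tadpole}, which has one vertex and one edge. It
acts as the Batalin-Vilkovisky operator
$\Delta=\partial_{y^i}\partial_{\theta_i}$ (see \cite{MW}). Since
$\Delta^2=0$, the right-hand side of \eqref{graph} vanishes for it.

\section{The master equation}\label{master}

Let $(\pi,\psi)$ be a twisted Poisson structure on $A$. An $A$-connection
$\nabla$ on $A$ extends to a derivation of degree 1 of both the product and
the bracket of $\W$, equal to $d$ on forms. Its curvature
$F\in\wedge^2A^*\otimes A^*\otimes A$ satisfies $\nabla^2=[F,\cdot]$ and
$\nabla F=0$.

\begin{definition}
A {\it solution} is an element $S=S_0+S_1+\cdots$ of degree 2 of $\W$, with
$S_m$ of $y$-degree $m$, such that
\begin{equation}\label{ME}
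F+\psi+\nabla S+\tfrac12[S,S]=0 .
\end{equation}
It is {\it adapted} if $S-S_0$ has $\theta$-degree at most 1. We set
$Q=\nabla+[S,\cdot]$.
\end{definition}

Any other connection is $\nabla+[\Gamma,\cdot]$, with
$\Gamma\in A^*\otimes A^*\otimes A$, and we identify the solution
$(\nabla,S)$ with $(\nabla+[\Gamma,\cdot],S-\Gamma)$. This preserves $Q$,
the property of being adapted, and $\gamma(S)$ for $\gamma$ in the graph
complex.

We also allow each $S_m$, $m\geqslant1$, to have coefficients in the
polynomial forms on a $p$-simplex, and we then add the de Rham differential
$d_{\rm dR}$ of the simplex to $\nabla$. Such solutions are the
$p$-simplices of a simplicial set $\Sol(A)$, and the adapted ones form a
simplicial subset $\Sad(A)$.

The component of $y$-degree 0 of \eqref{ME} is $\delta S_1=\Theta$, where
$\Theta=\nabla S_0+\psi$. For the connection that makes a frame parallel,
with $[e_i,e_j]=c_{ij}^ke_k$,
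\begin{equation}\label{Theta}
\Theta=\tfrac12\,d\pi^{jk}\,\theta_j\theta_k
+\tfrac12c_{ij}^k\e^i\e^j\theta_k+\psi .
\end{equation}

\begin{lemma}\label{chain}
a) $\ev\Theta=0$.

b) For each simplex of $\Sol(A)$,
$\ev\circ\,Q=(d_{\rm dR}+\dpp)\circ\ev$.
\end{lemma}

\begin{proof}
A change of connection modifies $\Theta$ by $-\delta\Gamma$, so we may work
locally and use \eqref{Theta}. It gives
$\ev\Theta=\frac12[\pi,\pi]-(\wedge^3\ps)\psi=0$.

It is enough to check b) on generators. On forms it follows from
\eqref{diff}, and $Qy^i\equiv-\eta^i$ modulo $y$. Write $S_1=y^ms_m$, so
that $\Theta=\eta^ms_m$. Then
$$\ev Q\theta_l=-\ev s_l=-\ev\partial_{\e^l}\Theta
=[\pi,e_l]-(\wedge^2\ps)(i_{e_l}\psi)=\dpp e_l .\qedhere$$
\end{proof}

Let $\N$ be a $\mathbb Q$-subspace of $\W$ which is the product of its
components of given degree and $y$-degree. We call it {\it admissible} if
it contains $F$ and $\Theta$, is closed under $\nabla$ and the bracket, and
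satisfies
\begin{equation}\label{E}
E\in\N,\quad\delta E=0,\quad\ev E=0\quad\text{imply}\quad E\in\delta\N .
\end{equation}
By \eqref{koszul}, $\W$ is admissible.

\begin{proposition}\label{contract}
If $\N$ is admissible, the simplicial set of solutions such that $S-S_0$
takes values in $\N$ is non-empty and contractible.
\end{proposition}

\begin{proof}
We extend a solution given on the boundary of a simplex, possibly empty, to
the simplex. Assume that $T=S_0+\dots+S_m$ has the required boundary values
and that $C=F+\psi+\nabla T+\frac12[T,T]$ has no term of $y$-degree less
than $m$. Its term $E$ of $y$-degree $m$ takes values in $\N$, and we must
solve $\delta S_{m+1}=E$. Since $\psi$ is closed and central,
$\nabla C+[T,C]=0$, whence $\delta E=0$. Moreover $\ev E=0$, trivially if
$m\geqslant1$ and by Lemma \ref{chain} if $m=0$. By \eqref{E} there is a
solution $S_{m+1}$. On the boundary it differs from the prescribed value by
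a form with values in $\N\cap\ker\delta$. Polynomial forms extend from the
boundary to the simplex, so this difference can be removed.
\end{proof}

\section{The graph classes and the modular class}\label{classes}

Given a volume form $\lambda\in\wedge^NA^*$, the modular section of
\cite{KL} is $Z_{\pi,\psi,\lambda}=X_{\pi,\lambda}+Y_{\pi,\psi}$, where
$$\langle\alpha,X_{\pi,\lambda}\rangle\lambda
={\mathcal L}_{\ps\alpha}\lambda+(\iota_\pi d\alpha)\lambda,\qquad
\langle\alpha,Y_{\pi,\psi}\rangle
=\tfrac12{\rm Tr}\big(\beta\mapsto\psi(\ps\alpha,\ps\beta,\cdot)\big).$$
With our sign conventions, $Y_{\pi,\psi}=\ps\iota_\pi\psi$.

\begin{theorem}\label{main1}
Let $(A,\pi,\psi)$ be a Lie algebroid with a twisted Poisson structure, and
let $S$ be a solution.

a) For each graph cocycle $\gamma$ of degree $k$, the $k$-vector
$\ev\gamma(S)$ is a $\dpp$-cocycle. Its class, $c_\gamma\in H^k(A^*)$, is
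independent of $\nabla$ and $S$, and depends only on the class of $\gamma$.

b) If $\nabla\lambda=0$, the tadpole defines a cocycle, and
$\ev\Delta S=-Z_{\pi,\psi,\lambda}$. In the smooth case its class is
independent of $\lambda$.
\end{theorem}

\begin{proof}
Since $\nabla$ preserves the pairing of $A$ and $A^*$,
$\nabla\gamma(S)=(-1)^e\gamma'(S)\nabla S$. For any graph and any simplex,
\eqref{graph} and \eqref{ME} then give
$$Q\gamma(S)=(\mathsf d\gamma)(S)-(-1)^e\gamma'(S)(F+\psi).$$
In the graph complex the last term vanishes, by the condition on valences.
Thus, by Lemma \ref{chain},
\begin{equation}\label{closed}
(d_{\rm dR}+\dpp)\ev\gamma(S)=\ev(\mathsf d\gamma)(S).
\end{equation}
Any two solutions are joined by a 1-simplex, and integrating
\eqref{closed} over it completes the proof of a).

For the tadpole the last term is $\pm{\rm Tr}F$, which vanishes if
$\nabla\lambda=0$. Replacing $\lambda$ by $f\lambda$ modifies $\nabla$ by
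an element $\Gamma$ of trace $\pm df/f$, and $\ev\Delta S$ by
$\pm\dpp\ln|f|$. To compute $\ev\Delta S$, we may use a parallel frame such
that $\lambda=\e^1\wedge\dots\wedge\e^N$. Differentiating
$\Theta=\eta^ms_m$, we find, modulo $\eta$,
$$\partial_{\theta_i}\partial_{\e^i}\Theta\equiv
\partial_{\theta_i}s_i-\pi^{mi}\partial_{\e^i}s_m,\qquad
\iota_\pi\Theta\equiv\pi^{mi}\partial_{\e^i}s_m .$$
Therefore $\ev\Delta S=\ev(\partial_{\theta_i}\partial_{\e^i}
+\iota_\pi)\Theta$, which by \eqref{Theta} is
$$\big(\rho(e_i)\pi^{ik}+c_{ij}^i\pi^{jk}-\iota_\pi d\e^k\big)e_k
-\ps\iota_\pi\psi=-X_{\pi,\lambda}-Y_{\pi,\psi}.\qedhere$$
\end{proof}

\begin{definition}
The classes $c_\gamma$ of part a) are the {\it graph classes} of
$(A,\pi,\psi)$.
\end{definition}

\section{Bivectors in normal form}\label{tame}

\begin{definition}
We say that $A$ is {\it tame} if it has a frame in which
$\pi=\sum_{j=1}^s\lambda_j\,e_{2j-1}\wedge e_{2j}$, where the $\lambda_j$
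are non-zero-divisors, $\lambda_j$ divides $\lambda_{j+1}$, and
$d\lambda_j\in\lambda_jA^*$.
\end{definition}

Over a field, $A$ is always tame.

\subsection{Adapted solutions}

\begin{lemma}\label{spencer}
If $A$ is tame, the space of elements of $\W$ of $\theta$-degree at most
$1$ satisfies \eqref{E}.
\end{lemma}

\begin{proof}
Let $z^i$ and $\zeta^i$ be the variables $y^i$ and $\e^i$, renumbered by
exchanging $2j-1$ and $2j$ for $j\leqslant s$. Then
$\delta=\delta_0+\delta_1$, with
$$\delta_0=\sum\zeta^i\partial_i,\qquad
\delta_1=\sum\ell_i\theta_i\partial_i,\qquad
\partial_i=\partial/\partial z^i,$$
where each $\ell_i$ is $0$ or some $\pm\lambda_j$. Let $E$ satisfy the
hypotheses of \eqref{E}. Its part of $\theta$-degree 0 is $\delta_0$-closed
and has no component in $R$, so it is equal to $\delta_0G$, with $G$ of
$\theta$-degree 0. Replacing $E$ by $E-\delta G$, we may assume that $E$
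belongs to the space $\mathcal P$ of elements that are linear in $\theta$
and killed by $\delta_1$. It remains to prove that $\ev$ is injective on
the cohomology of $(\mathcal P,\delta_0)$.

Give $z^i$, $\zeta^i$, $\theta_i$ and $e_i$ the weight
$1_i\in\mathbb N^N$. All the maps preserve weights. The part of
$\mathcal P$ of weight $a$ is
$\bigoplus_{I\subset\supp a}\zeta^IL(a-1_I)$, where $L(b)$ consists of the
elements
$$\sum_{k\in\supp b}c_k\,\theta_k\,\partial_k(z^b/b!),\qquad
\ell_ic_k=\ell_kc_i\quad\text{for all } i,k\in\supp b .$$
The map $\partial_j:L(b)\to L(b-1_j)$ restricts the family $(c_k)$ to
$\supp(b-1_j)$. For $j\in\supp a$, the complex is, up to a shift, the cone
of $\partial_j$, acting from the summands with $j\notin I$ to those with
$j\in I$. If some $a_j\geqslant2$, this map is bijective and the complex is
acyclic.

Otherwise $a=1_T$. Choose $j\in T$ such that $\ell_j$ is a multiple of all
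the $\ell_i$, $i\in T$. For $U\subset T\setminus\{j\}$, consider
$\partial_j:L(1_U+1_j)\to L(1_U)$. If $\ell_i\neq0$ for some $i\in U$, it
is bijective, the inverse being given by $c_j=(\ell_j/\ell_i)c_i$. If not,
it is onto with kernel $Rz^U\theta_j$. Our complex is thus
quasi-isomorphic to the subcomplex formed by these kernels. The latter is
the part of weight $(1,\dots,1)$ of the polynomial de Rham complex in the
variables $z^i$ with $i\in T\setminus\{j\}$ and $\ell_i=0$. It is acyclic
unless there is no such variable. In that case it is
$R\,\zeta^{T\setminus\{j\}}\theta_j$, on which $\ev$ is multiplication by
the non-zero-divisor $\pm\prod_{i\in T\setminus\{j\}}\ell_i$.
\end{proof}

\begin{proposition}\label{adapted}
a) If $S$ is an adapted simplex, $\gamma(S)=0$ for all $\gamma$ in the
graph complex.

b) If $A$ is tame, $\Sad(A)$ is non-empty and contractible.
\end{proposition}

\begin{proof}
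a) The term $S_0$ does not contribute. Each vertex therefore admits at most
one $\theta$-derivative, while each edge requires one, and
$e\geqslant3n/2>n$.

b) Set $\nabla e_{2j-1}=-(d\lambda_j/\lambda_j)e_{2j-1}$ for
$j\leqslant s$, and make the other $e_i$ parallel. Then $\nabla\pi=0$, so
$\Theta$ has $\theta$-degree at most 1, and the space of Lemma
\ref{spencer} is admissible.
\end{proof}

\subsection{The Pfaffian ideals}

Let $P_j\subset R$ be the ideal generated by the coefficients of
$\pi^{\wedge j}$.

\begin{lemma}\label{pfaff}
a) The ideals $P_j$ are preserved by $\rho(\ps\alpha)$, for all
$\alpha\in A^*$.

b) If $R$ is a local domain, and if all the $P_j$ are principal and
preserved by $\rho(A)$, then $A$ is tame.
\end{lemma}

\begin{proof}
a) By \eqref{diff}, $[\ps\alpha,\pi]$ is in the image of $\wedge^2\ps$.
Since $\ps\beta_1\wedge\ps\beta_2=\ps\beta_1\wedge i_{\beta_2}\pi$, it is
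the image of $\pi$ under an $R$-linear derivation of $\wedge^\bullet A$.
Hence the coefficients of $[\ps\alpha,\pi^{\wedge j}]$ belong to $P_j$.
Modulo $P_j$, they are the derivatives of those of $\pi^{\wedge j}$.

b) If $\pi\neq0$, one of its coefficients, $\lambda_1$, generates $P_1$. In
a suitable frame, $\pi=\lambda_1(e_1\wedge e_2+\pi')$, where $\pi'$ does
not involve $e_1$ or $e_2$, and $P_j(\pi)=\lambda_1^jP_{j-1}(\pi')$. By
induction we obtain the normal form, with
$P_j=(\lambda_1\cdots\lambda_j)$. These ideals being preserved,
$d\lambda_j/\lambda_j\in A^*$.
\end{proof}

\section{An obstruction in codimension 2}\label{obstruction}

In this section and the next, $\gamma$ is a graph cocycle of degree 2.

\subsection{Models}

Let $(A_K,\pi,\psi)$ be defined over a field $K$. A {\it model} is a Lie
algebroid $A\subset A_K$ over a ring $R$ with field of fractions $K$, such
that $K\otimes A=A_K$, $\pi\in\wedge^2A$ and $\psi\in\wedge^3A^*$. Then
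$\Sol(A)\subset\Sol(A_K)$. If one connection restricts to all the models of
a family, the intersection of their algebras $\W$ is admissible, by
\eqref{koszul}. {\it Their common solutions then form a non-empty
contractible simplicial set.}

For a $p$-simplex $S$, let
$I_p(S)=\pm\int\ev\gamma(S)\in\wedge^{2-p}A_K$. By \eqref{closed} and
Stokes' formula, we can choose the signs so that $I_0(S)=\ev\gamma(S)$ and
$\dpp I_p=I_{p-1}\partial$. A 1-cycle $\ell$ of $\Sol(A_K)$ bounds a
2-chain $\sigma$, and we set ${\sf a}(\ell)=I_2(\sigma)\in K$. This is
independent of $\sigma$, because $\Sol(A_K)$ is contractible and $I_3=0$.
By Propositions \ref{contract} and \ref{adapted},

\noindent$\bullet$ $\dpp{\sf a}(\ell)=I_1(\ell)$,

\noindent$\bullet$ ${\sf a}(\ell)\in R$ if $\ell$ lies in $\Sol(A)$, for a
model $A$ over $R$,

\noindent$\bullet$ ${\sf a}(\ell)=0$ if $\ell$ lies in $\Sad(A_K)$.

We call $f\in R$ {\it stable} if $df\in fA^*$, and {\it Poisson} if
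$\ps df\in fA$. Assume that $(R,\m)$ is local, that $f\in\m$ is Poisson,
and that $df\notin\m A^*$. In a frame such that $\e^1=df$,
$$A^f=\{X\in A\mid\rho(X)f\in fR\}=\langle fe_1,e_2,\dots,e_N\rangle$$
is a model in which $f$ is stable. The connection that makes the $e_i$
parallel restricts to both $A$ and $A^f$.

\subsection{The polar part along a divisor}

Let $A$ be a model over a discrete valuation ring $R$ with uniformizer $f$.
Set $A^{\log}=A^f$ if $f$ is Poisson and not stable, and $A^{\log}=A$
otherwise. By Lemma \ref{pfaff}, $A^{\log}$ is tame. Indeed, either $f$ is
stable in it, or $f$ is not Poisson, in which case each $P_j$ is $0$ or
$R$.

Fix vertices $S\in\Sol(A)$ and $S_*\in\Sad(A_K)$, and an edge $p$ of
$\Sol(A_K)$ from $S$ to $S_*$. The simplicial sets
$$U_1=\Sol(A),\qquad U_2=\Sol(A^{\log}),\qquad U_3=\Sad(A_K)$$
are contractible, as are $U_1\cap U_2$ and $U_2\cap U_3$. We can therefore
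go from $S$ to $S_*$ along three consecutive edges, $p_i\in U_i$. The
{\it polar part} of $p$ is
\begin{equation}\label{polar}
h={\sf a}(p-p_1-p_2-p_3)\in K/R .
\end{equation}
It is well-defined. Indeed, since the two intersections are connected, two
choices of $p_1+p_2+p_3$ differ by a sum of cycles of $U_1$, $U_2$ and
$U_3$.

The polar part is compatible with any extension $R\subset R'$ of discrete
valuation rings to which the anchor extends. In fact, if $f=ug^e$ with $g$
a uniformizer and $u$ a unit of $R'$, then $df/f=e\,dg/g+du/u$, so that
$(R'\otimes A)^{\log}=R'\otimes A^{\log}$.

\begin{lemma}\label{nopole}
If $A$ is tame and $p$ lies in $\Sol(A)$, then $h=0$.
\end{lemma}

\begin{proof}
It suffices to find a vertex in $U_1\cap U_2\cap U_3$. We can then take
$p_2$ degenerate and $p_3$ in $\Sad(A)$, so that the cycle in \eqref{polar}
lies in $U_1$.

If $A^{\log}=A$, such a vertex exists. Otherwise $f$ is not stable, the
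$\lambda_j$ are units, and we may assume that they are equal to 1. The
image of $\ps$ is a direct summand, so $\ps df=f\ps\beta$ with
$\beta\in A^*$. We may take the element $df-f\beta$ of $\ker\ps$ as $\e^N$,
and then $A^{\log}=\langle e_1,\dots,e_{N-1},fe_N\rangle$. Make the $e_i$
parallel, and let $\N$ be the part of $\W(A)\cap\W(A^{\log})$ of
$\theta$-degree at most 1. In each $y$-degree,
$$\N=\bigoplus_w f^{\max(w,0)}R\otimes_{\mathbb Q}\N_w ,$$
where $\N_w$ is the rational span of the monomials of $\theta$-degree at
most 1 whose degree in $\theta_N$ exceeds their degree in $(\e^N,y^N)$ by
$w$. The maps $\delta$ and $\ev$ have rational coefficients and preserve
$w$. Lemma \ref{spencer}, applied over $\mathbb Q$, shows that $\N$
satisfies \eqref{E}. Thus $\N$ is admissible.
\end{proof}

\subsection{The obstruction}

Let $A$ be a model over a regular Noetherian domain $R$. Choose $S$, $S_*$
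and $p$ as above. For each prime $D$ of height 1, we obtain a polar part
$h_D\in K/R_D$. Other choices $S'$, $S'_*$, $p'$ add one and the same
element of $K$ to all the $h_D$, as one sees by joining $S$ to $S'$ in
$\Sol(A)$ and $S_*$ to $S'_*$ in $\Sad(A_K)$. There is an $f\neq0$ such
that $A[1/f]$ is tame. If we choose $S_*$ and $p$ over $R[1/f]$, Lemma
\ref{nopole} shows that $h_D=0$ when $f\notin D$. Thus $(h_D)$ defines an
element
$$o(A)\in H(R)={\rm coker}\Big(K\to\bigoplus_DK/R_D\Big).$$

\begin{proposition}\label{primitive}
If $o(A)=0$, then $c_\gamma=0$.
\end{proposition}

\begin{proof}
Let $h\in K$ represent all the $h_D$, and set
\begin{equation}\label{v}
v=\dpp h-I_1(p).
\end{equation}
Then $\dpp v=I_0(S)-I_0(S_*)=\ev\gamma(S)$. Modulo $A_D=R_D\otimes A$, the
vector $v$ is equal to $-I_1(p_1+p_2+p_3)$. Now $I_1(p_1)\in A_D$,
$I_1(p_2)\in A_D^{\log}\subset A_D$ and $I_1(p_3)=0$. Since $R$ is normal,
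$v\in A$.
\end{proof}

\subsection{Modifications in dimension 2}

Let $(R,\m)$ be regular and local, of dimension 2. Let $r\leqslant2$ be the
rank of $d:\m/\m^2\to A^*/\m A^*$. Choose a frame such that $\e^i=dx_i$,
with $x_i\in\m$, for $i\leqslant r$. The sections of $A$ whose anchor
preserves $\m$ form the Lie subalgebra
$\sum_{i\leqslant r}\m e_i+\sum_{i>r}Re_i$. Their anchors lift to the
blow-up $Y$ of $\m$, and are tangent to the exceptional curve. If $R'$ is
the local ring of a closed point of $Y$, and $\m R'=tR'$, these sections
generate a Lie algebroid over $R'$,
\begin{equation}\label{transform}
A'=\langle te_1,\dots,te_r,e_{r+1},\dots,e_N\rangle ,
\end{equation}
in which $t$ is stable. It is a model provided that
\begin{equation}\label{B}
\ps dx\in\m A\quad\text{and}\quad\{x,x'\}\in\m^2,\qquad
\text{for all }x,x'\in\m .
\end{equation}

\begin{proposition}\label{moves}
Assume that $o(A)\neq0$.

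a) The completion of $A$ has a non-zero obstruction.

b) If $f\in\m$ is Poisson and $df\notin\m A^*$, then $o(A^f)\neq0$.

c) If \eqref{B} holds, then $o(A')\neq0$ at some closed point of $Y$.
\end{proposition}

\begin{proof}
a) Choose $p$ over a tame $A[1/f]$. At a prime of height 1 of $\widehat R$
lying over $D$, the polar part is the image of $h_D$. At one lying over
$0$, it vanishes by Lemma \ref{nopole}. The new obstruction is therefore
the image of $o(A)$ under the natural map $H(R)\to H(\widehat R)$, which is
the isomorphism of local cohomology groups
$H^2_\m(R)\simeq H^2_\m(\widehat R)$.

b) Take for $S$ a common solution of $A$ and $A^f$. The two models agree at
each $D\neq(f)$. At $D=(f)$ we have $A^f_D=A_D^{\log}$, and we can use the
same edges for both, with $p_1$ degenerate. Thus $o(A^f)=o(A)$.

c) The connection that makes the $e_i$ parallel restricts to $A$ and to all
the $A'$, so we can take for $S$ a common solution. We obtain a polar part
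for each prime divisor of $Y$, which is equal to $h_D$ for the divisors
other than the exceptional curve. If all the $o(A')$ vanished, these polar
parts would define a section of the sheaf $K/{\mathcal O}_Y$. Since
$H^1(Y,{\mathcal O}_Y)=0$, it would come from an element of $K$, and $o(A)$
would vanish.
\end{proof}

\section{Vanishing of the classes of degree 2}\label{vanishing}

\subsection{Two lemmas}

Here $(R,\m)$ is a complete regular local ring of dimension 2.

\begin{lemma}\label{canblow}
If \eqref{B} does not hold, then $o(A)=0$.
\end{lemma}

\begin{proof}
A tame model has no obstruction, by Lemma \ref{nopole}.

Assume first that $\ps dx\notin\m A$ for some $x\in\m$. Then some
derivation $\xi=\rho(\ps\alpha)$ satisfies $\xi x=1$. By Taylor's formula,
$R=R_0[[x]]$, where $R_0=\ker\xi$ is a discrete valuation ring, and the
non-zero ideals preserved by $\xi$ are generated by the powers of a
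uniformizer $z$ of $R_0$. This applies to the non-zero $P_j$. It also
applies to the ideal generated by $z$ and $\rho(A)z$, because
$\xi\rho(X)z=\rho([\ps\alpha,X])z$. If $z$ is stable, or if each $P_j$ is
$0$ or $R$, then $A$ is tame. Otherwise $dz\notin\m A^*$, and $z$ is
Poisson by Lemma \ref{pfaff} a). The Pfaffian ideals of $A^z$ are again
preserved by $\xi$, so $A^z$ is tame, and Proposition \ref{moves} b)
applies.

Assume now that only the second condition in \eqref{B} fails. The bracket
induces a non-zero skew-symmetric bilinear operation on the plane
$\m/\m^2$, so $\m=(x,u)$ with $\{x,u\}\equiv u$ modulo $\m^2$. The
derivation $\xi=\{x,\cdot\}$ kills $x$ and maps $R$ into $\m$. Write
$\xi u=cu+bx^n$, with $c\in1+\m$ and $n\geqslant2$. Then $u'=u+bx^n$
satisfies $\xi u'\equiv cu'$ modulo $\m^{n+1}$. Iterating and passing to
the limit, we may assume that $\xi u=cu$.

We claim that $u$ is Poisson. Let $T=[dx,\cdot]_{\pi,\psi}$. By
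\eqref{bracket}, $T\alpha\equiv-d(\rho(\ps\alpha)x)$ modulo $\m$. Thus $T$
induces a linear endomorphism of $A^*/\m A^*$ whose image is contained in
the span of $dx$ and $du$, with $Tdx=0$ and $Tdu=du$. Its eigenvalues lie
in $\{0,1\}$. Define $\phi:A^*\to R/(u)$ by
$\phi(\alpha)=\rho(\ps\alpha)u$. Since $\rho\circ\ps$ preserves brackets,
$\phi\circ T=(\xi-c)\circ\phi$. On $R/(u)$, the derivation $\xi$ strictly
increases the order in $x$. If $\phi$ were non-zero, its leading
coefficient would be an eigenvector of the transpose of $T$ with eigenvalue
$-1$. Hence $\phi=0$, as claimed.

Finally $du\notin\m A^*$, because $\ps dx\in\m A$ and $\{x,u\}\notin\m^2$.
The form $du/u$ belongs to the dual of $A^u$, and $\pi(dx,du/u)=c$ is a
unit. The first case applies to $A^u$, and we conclude by Proposition
\ref{moves} b).
\end{proof}

Each non-zero Pfaffian ideal can be written as $P_j=gJ$, where $g$ is a
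product of stable primes, and no stable prime divides all the elements of
$J$. We call $J$ the $j$-th {\it residual ideal}. If all the residual
ideals are equal to $R$, then $A$ is tame. We denote the $\m$-adic order by
$\ord$.

\begin{lemma}\label{residual}
Assume \eqref{B} and $r\leqslant1$. Let $R'$ be the completed local ring of
a closed point of $Y$, whose residue field has degree $q$ over that of $R$.
Let $J$ and $J'$ be the $j$-th residual ideals of $A$ and $A'$, and
$\mu=\ord J$. Then

a) $J'\supset t^{r-\mu}JR'$,

b) the image of $J'$ in $R'/(t)$ has order at most $\mu/q$. In particular,
$\ord J'\leqslant\mu/q$.
\end{lemma}

\begin{proof}
Since $dg/g\in A'^*$, the prime factors of $g$ in $R'$ are stable, and so
is $t$. If $r=0$, the new Pfaffian ideal is $P_jR'$, and
$J'\supset t^{-\mu}JR'$. If $r=1$, write $J=\mathfrak a+\mathfrak b$, where
$\mathfrak b$ comes from the terms of $\pi^{\wedge j}$ that contain $e_1$
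and $\mathfrak a$ from the others. The new Pfaffian ideal is
$g(\mathfrak a+t^{-1}\mathfrak b)R'$. Therefore $J'$ contains
$t^{1-\mu}\mathfrak a+t^{-\mu}\mathfrak b$ if $\ord\mathfrak b=\mu$, and
$t^{-\mu}\mathfrak a+t^{-1-\mu}\mathfrak b$ if $\ord\mathfrak b>\mu$.

This proves a). It also shows that $J'$ always contains $t^{-\mu}b$ for
some $b\in J$ of order $\mu$. On the exceptional line this element is given
by the initial form of $b$, which has degree $\mu$, whence b).
\end{proof}

\subsection{The local obstruction}

\begin{proposition}\label{local}
Over a regular local ring of dimension $2$, $o(A)=0$.
\end{proposition}

\begin{proof}
Assume the contrary. Proposition \ref{moves} and Lemma \ref{canblow} yield
an infinite sequence of completed transforms $(R_n,\m_n,A_n)$, with
$o(A_n)\neq0$. Let $t_n$ be an equation of the last exceptional curve. It
is stable, so the corresponding rank satisfies $r_n\leqslant1$ for
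$n\geqslant1$. No $A_n$ is tame. By Lemma \ref{residual} b), after
discarding finitely many terms, we may assume that the residue fields are
all equal and that, for some fixed $j$, the residual ideals $J_n$ and their
images in $R_n/(t_n)$ all have the same order $\mu\geqslant1$.

{\it Step 1. There is no such sequence with $r_n=0$ for all $n$.}
In that case $A_n=R_n\otimes A_0$. For a non-zero Pfaffian ideal $P$, let
$P^+$ be the ideal generated by $P$ and $\rho(A_n)P$. Both ideals are
extended from $R_0$. Along a sequence of quadratic transforms of regular
local rings of dimension 2, every ideal eventually becomes principal
\cite[Appendix 5]{ZS}, and completion does not affect this. Thus $P$ and
$P^+$ are principal for large $n$. Since $\rho(A_n)$ preserves the powers
of $\m_n$, they have the same order, and they are therefore equal. Hence
$A_n$ is tame, a contradiction. This step uses only that $o(A_n)\neq0$ and
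$r_n=0$.

{\it Step 2. If $r_n=1$, then $\m_nR_{n+1}=t_nR_{n+1}$ and $r_{n+1}=1$.}
Write $\m_n=(t_n,z)$. Suppose that $t_n$ does not generate $\m_nR_{n+1}$.
Then we can take $t_{n+1}=z$, and $\m_{n+1}=(z,t_n/z)$. Both generators are
stable, so $r_{n+1}=0$. The ideal $J_n$ contains an element
$b=uz^\mu+t_nb'$, with $u$ a unit and $\ord b'\geqslant\mu-1$, and
$z^{-\mu}b$ is a unit of $R_{n+1}$. By Lemma \ref{residual} a),
$z\in J_{n+1}$. Hence $\mu=1$ and, since $J_{n+1}$ has order 1 modulo $z$,
$J_{n+1}=\m_{n+1}$. The same lemma now gives $J_{n+2}=R_{n+2}$, which is
impossible.

Thus $t_n$ generates $\m_nR_{n+1}$. After subtracting a multiple of $t_n$
from $z$, we have $\m_{n+1}=(t_n,z/t_n)$. In a frame such that $\e^1=dz$,
the function $\rho(t_ne_1)(z/t_n)$ is a unit, so $r_{n+1}=1$.

{\it Step 3.} By the first two steps, we may assume that $r_n=1$ and
$t_n=t$ for all $n\geqslant0$. The successive corrections of $z$ are
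multiples of $t,t^2,\dots$, which can be taken in $R_0$. They converge to
an element $z\in R_0$ such that $\m_n=(t,z_n)$ for all $n$, where
$z_n=z/t^n$. Choose a frame of $A_0$ with $\e^1=dz$. From
$$dz_n=t^{-n}\e^1-nz_n\,dt/t$$
we see by induction that $A_n=\langle t^ne_1,e_2,\dots,e_N\rangle$.
Therefore $\pi^{1l}\in t^nR_n$ for all $l$ and $n$. The map
$R_0/(z)\to R_n/(z_n)$ preserves the order in $t$, so $\pi^{1l}\in zR_0$.
It follows that $z_n$ is Poisson in $A_n$, and that
$$A_n^{z_n}=\langle ze_1,e_2,\dots,e_N\rangle=R_n\otimes A_0^z .$$
These models have non-zero obstructions, by Proposition \ref{moves} b).
They have $r=0$, since $t$ and $z_n$ are stable in them. This contradicts
Step 1.
\end{proof}

\subsection{The vanishing theorem}

\begin{theorem}\label{main2}
Let $(A,\pi,\psi)$ be a Lie algebroid with a twisted Poisson structure over
a regular Noetherian ring containing $\mathbb Q$. Then $c_\gamma=0$ for
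every graph cocycle $\gamma$ of degree $2$.
\end{theorem}

\begin{proof}
We may assume that the ring $R$ is a domain. Its Cousin complex is exact
\cite{Sh}. In particular, an element of $H(R)$ vanishes as soon as its
image in $H(R_{\mathfrak p})$ vanishes for each prime $\mathfrak p$ of
height 2. By Proposition \ref{local}, $o(A)=0$, and Proposition
\ref{primitive} applies.
\end{proof}

Over such a ring, the modular class is thus the only class of degree at
most 2 provided by Theorem \ref{main1} that can be non-zero.

\begin{corollary}\label{analytic}
The graph classes of degree $2$ vanish for twisted Poisson structures on

a) algebraic Lie algebroids over smooth affine varieties in characteristic
zero, and formal or convergent germs of Lie algebroids,

b) holomorphic Lie algebroids over Stein manifolds,

c) real-analytic Lie algebroids.

\noindent In the $C^\infty$ case, for each point there is a section $v$
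such that $\ev\gamma(S)-\dpp v$ vanishes to infinite order at that point.
\end{corollary}

\begin{proof}
The rings in a) are regular. The last assertion follows from the formal
case and Borel's lemma.

b) Let $M$ be a connected Stein manifold, $R={\mathcal O}(M)$, and $K$ the
field of meromorphic functions. The sections of a vector bundle on $M$ form
a finitely generated projective module. Choose $S$ over $R$, and $S_*$ and
$p$ over a tame $A[1/f]$. Each irreducible component $D$ of $\{f=0\}$
defines a discrete valuation of $K$, hence a polar part $h_D$. At each
$x\in M$, the obstruction over the regular ring ${\mathcal O}_x$ vanishes.
Polar parts being compatible with extensions, there is a meromorphic germ
$h_x$, with poles only on $\{f=0\}$, whose polar part along each branch of
each $D$ is $h_D$. These germs define a first Cousin problem, which has a
solution $h\in K$ by Cartan's Theorem B. The section \eqref{v} then has no
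poles.

c) The structure extends to a complexification of the base, which can be
taken to be Stein \cite{G}. Apply b), restrict, and take the real part of
the primitive.
\end{proof}

\section{Examples}\label{examples}

\noindent{\bf Example 1. Bivectors of constant rank.}
Let $(A,\pi,\psi)$ be smooth, with $\pi$ of constant rank. There is a
connection such that $\nabla\pi=0$, and $A$ is locally tame. By a partition
of unity, the conclusion of Lemma \ref{spencer} holds globally. An adapted
solution exists, and the graph classes of all degrees vanish. The modular
class need not vanish \cite{KY}. Indeed, the inequality $e>n$ of
Proposition \ref{adapted} fails for the tadpole.

\medskip

\noindent{\bf Example 2. Kontsevich's flows.}
Let $\pi$ be a Poisson structure on $\mathbb R^N$, with $A$ the tangent
bundle, $\psi=0$ and $\nabla$ the flat connection. Then
$S=\frac12\pi^{ij}(x+y)\theta_i\theta_j-\e^i\theta_i$ is a solution, and
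$\ev\gamma(S)$ is the multivector $\gamma(\pi)$ of \cite{K1}. Thus, if
$\pi$ is polynomial (resp., analytic) and $\gamma$ has degree 2, there is a
polynomial (resp., analytic) vector field $v$ such that
$\gamma(\pi)=[\pi,v]$.

\begin{proposition}
The star-products associated to a real-analytic Poisson structure on
$\mathbb R^N$ by the stable formality morphisms are all equivalent.
\end{proposition}

\begin{proof}
By \cite{Do} and \cite{Wi}, any two such morphisms differ, up to homotopy,
by the $L_\infty$-automorphism $\exp\gamma$ of the multivector fields,
where $\gamma$ is a series of graph cocycles of degree 2. Homotopic
morphisms yield equivalent star-products, as do gauge equivalent formal
Poisson structures. Let $\pi_t$ be the image of $\pi_0=\hbar\pi$ under
$\exp t\gamma$. Applying Corollary \ref{analytic} to each term of $\gamma$,
we obtain $\gamma(\pi_0)=[\pi_0,v_0]$, with $v_0$ divisible by $\hbar$. The
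tangent map of $\exp t\gamma$ at $\pi_0$ intertwines $[\pi_0,\cdot]$ and
$[\pi_t,\cdot]$, and sends $\gamma(\pi_0)$ to $\gamma(\pi_t)$. If $v_t$ is
the image of $v_0$, then $\dot\pi_t=[\pi_t,v_t]$. Hence $\pi_1$ is gauge
equivalent to $\pi_0$.
\end{proof}

\noindent{\bf Example 3. Odd and nilpotent coordinates.}
For each odd $l\geqslant3$ there is a cocycle $\gamma$ of degree 2, with
$l+1$ vertices, in which the wheel with $l$ spokes has a non-zero
coefficient \cite{Wi}. For $l=3$ it is the tetrahedron.

\begin{proposition}
For such a cocycle, $\gamma(\pi)$ fails to be a coboundary for some
polynomial Poisson structure on $\mathbb R^{3|2}$, and for some Poisson
structure on an affine space over a finitely generated commutative
$\mathbb Q$-algebra.
\end{proposition}

\begin{proof}
Let $a,u_1,u_2$ be even coordinates and $u_3,u_4$ odd ones. Set
$$E=(1+s)u_1\partial_1+(2-s)u_2\partial_2+u_3\partial_3+2u_4\partial_4,
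\qquad\beta=u_3u_4\,\partial_1\wedge\partial_2 ,$$
where $s\in\mathbb Q$. Since $[E,\beta]$, $E\wedge\beta$ and
$[\beta,\beta]$ vanish, $\pi=\partial_a\wedge E+a^l\beta$ is Poisson. Let
$\chi$ be the linear form that extracts the coefficient of the monomial
$\beta$. Each monomial of a coboundary $[\pi,v]$ is divisible by $a$, by
$\partial_a$ or by some $u_i\partial_i$, so $\chi([\pi,v])=0$.

By homogeneity in $u_1$, the terms of $\chi(\gamma(\pi))$ have $a^l\beta$
at exactly one vertex. Each other vertex is trivalent and is joined to that
one through $\partial_a$, so these vertices form disjoint polygons. A
polygon of length $k$ contributes a multiple of the supertrace
$${\rm str}\,E^k=(1+s)^k+(2-s)^k-1-2^k=k(1-2^{k-1})s+O(s^2).$$
At first order in $s$ only the wheel contributes. Its contribution is not
zero, since the two orientations of the rim are exchanged by an even
symmetry. Thus $\chi(\gamma(\pi))\neq0$ for small $s\neq0$.

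Now let $B$ be generated by the coefficients of a bivector $\pi$ of
polynomial degree at most $l+2$ on $\mathbb Q^N$, and by those of a linear
form $\chi$ on the quadratic parts of bivectors. Impose the relations
$[\pi,\pi]=0$ and $\chi([\pi,v])=0$ for all $v$. If $\gamma(\pi)$ were a
coboundary over $B$, then $\chi(\gamma(\pi))$ would lie in the ideal of
relations. By complete reducibility and the first fundamental theorem for
$GL_N$, it would be a linear combination of complete contractions of the
relations with $\pi$ and $\chi$. By homogeneity, the number of indices
involved is bounded independently of $N$. For $N$ large, the second
fundamental theorem shows that this is an identity between contraction
diagrams. It would then hold on $\mathbb R^{3|2}$, which contradicts the
first part.
\end{proof}

The graph classes of degree 2 are therefore not identically zero, and the
hypothesis on the ring in Theorem \ref{main2} cannot simply be omitted. For
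these cocycles, no formula built from graphs alone can give the primitive.

\medskip

\noindent{\bf Remark.}
Two questions are left open. We have not proved that the classes of degree
2 vanish for every $C^\infty$ structure, since the reduction to codimension
2 uses the exactness of the Cousin complex. Nor do we know whether a graph
class of degree greater than 2 can be non-zero on a manifold.

\end{document}
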